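\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
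\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}

\title{Reflection factorizations and Euler characteristics of affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Euler characteristic of every affine Springer fiber in the affine flag variety of a complex semisimple group. The answer is a positive sum over the shortest factorizations of a Weyl group element into reflections, weighted by root valuations. For slope $m/n$ in type $A$ it reduces to the number $m^{n-1}$ of rational slope parking functions. We refine the formula by characters of the component group of the centralizer. We also obtain a product formula, generalizing the rational Catalan numbers, for all elliptic equivalued fibers in the affine Grassmannian. The proof identifies the Euler characteristic with the degree of a holomorphic map on a Hurwitz space.
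\end{abstract}

\maketitle

\section{Introduction}

Affine Springer fibers \cite{KL} are one of the main geometric sources of Catalan combinatorics. Lusztig and Smelt \cite{LS} showed that the fiber of slope $m/n$ for $SL_n$ is paved by $m^{n-1}$ affine cells. Fan \cite{Fan} and Sommers \cite{So} extended the count to slope $m/h$ in any type, where $h$ is the Coxeter number: the cells correspond to the alcoves in a simplex, now called the Sommers region. Gorsky, Mazin and Vazirani \cite{GMV} matched these alcoves in type $A$ with $m/n$-parking functions and with a basis of a finite-dimensional representation of the double affine Hecke algebra (DAHA).

These fibers are very special. A general affine Springer fiber has no torus action with isolated fixed points, and by an example of Bernstein and Kazhdan \cite[Appendix]{KL} it can have irrational components. For $GL_n$ its Euler characteristic can be approached through plane curve singularities \cite{Pi,Ma}, and Kivinen and Tsai \cite{KT} found combinatorial formulas for its weight polynomial. In other types, Goresky, Kottwitz and MacPherson \cite{GKM1} reduced the equivalued case to Hessenberg varieties, and Oblomkov and Yun \cite{OY} used this to compute a number of homogeneous examples. Trinh \cite{Tr} conjectured a general relation with Hecke algebra traces of braids. To our knowledge, no general formula for the Euler characteristic was known outside type $A$, even for homogeneous elements.

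In this paper we find such a formula. Let $G$ be a simply connected complex semisimple group of rank $r$, with Cartan subalgebra $\ft$, Weyl group $W$ and coroot lattice $Q^\vee$. A regular semisimple element $\gamma\in\fg[[t]]$ is conjugate over the field of Puiseux series to some $\gamma(t)\in\ft[[t^{1/d}]]$. Going once around $t=0$ transforms $\gamma(t)$ by an element $w\in W$. For a root $\alpha$, let $\nu_\alpha\in\mathbb Q_{\ge0}$ be the order of $\alpha(\gamma(t))$. The lattice $L_\gamma=(Q^\vee)^w$ acts freely on the affine Springer fiber $\Fl_\gamma$, with compact quotient. Put $\ell(w)=\operatorname{codim}\ft^w$ and
$$
\Red(w):=\{(\alpha_1,\ldots,\alpha_{\ell(w)})\ \text{positive roots}\ :\ s_{\alpha_1}\cdots s_{\alpha_{\ell(w)}}=w\}.
$$

\begin{theorem}\label{thm:main}
For every regular semisimple $\gamma\in\fg[[t]]$ one has, with $\ell=\ell(w)$,
$$
\chi(\Fl_\gamma/L_\gamma)=\frac{|W|}{\ell!}\sum_{(\alpha_1,\ldots,\alpha_\ell)\in\Red(w)}
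\big[Q^\vee:L_\gamma+\Z\alpha_1^\vee+\cdots+\Z\alpha_\ell^\vee\big]\ \nu_{\alpha_1}\cdots\nu_{\alpha_\ell}.
$$
\end{theorem}

\begin{corollary}
The Euler characteristic of $\Fl_\gamma/L_\gamma$ is always positive, and depends only on the root valuation datum $(w,\nu)$ in the sense of \cite{GKM2}.
\end{corollary}

The main case is that of {\em elliptic} $\gamma$, which means that $\ell(w)=r$ and $L_\gamma=0$. Then the finite group $\Lambda_w=Q^\vee/(1-w)Q^\vee$ of components of the centralizer of $\gamma$ acts on cohomology. For a character $\kappa$ of $\Lambda_w$, let $\chi_\kappa$ denote the Euler characteristic of the $\kappa$-isotypic part. Let $\Red_\kappa(w)\subset\Red(w)$ consist of the sequences with $\kappa(\alpha_i^\vee)=1$ for all $i$.

\begin{theorem}\label{thm:kappa}
For every elliptic $\gamma$ and every $\kappa$ one has
$$
\chi_\kappa(\Fl_\gamma)=\frac{|W|}{r!}\sum_{(\alpha_1,\ldots,\alpha_r)\in\Red_\kappa(w)}\nu_{\alpha_1}\cdots\nu_{\alpha_r}.
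$$
\end{theorem}

This is the general form of the number of parking functions. The rational Catalan numbers also generalize. Let $\Gr_\gamma$ be the affine Springer fiber in the affine Grassmannian.

\begin{theorem}\label{thm:gr}
Suppose that $\gamma$ is elliptic and all $\nu_\alpha$ are equal to the same number $\nu$. Write the eigenvalues of $w$ as $e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_r}$ with $0<\theta_i<1$. Then
$$
\chi_\kappa(\Gr_\gamma)=\frac{\sharp\Red_\kappa(w)}{r!}\prod_{i=1}^r(\nu+\theta_i).
$$
\end{theorem}

The proofs are uniform in the type of $G$. We realize $\Fl_\gamma$ inside a Hitchin fiber and move a transversal slice to the Hitchin fibration off this fiber. The Euler characteristic becomes the number of ``rational'' cameral curves in the new slice. This step adapts the method of Beauville \cite{Be} and of Fantechi, G\"ottsche and van Straten \cite{FGS} for compactified Jacobians (see also \cite{MS}), and uses the geometry developed by Ng\^o \cite{Ngo}. The main new step is to count the rational curves. They are the solutions of an equation $\Psi(y)=c$, where $y$ is a $W$-cover of the disc with $r$ simple branch points $u_i$ and monodromies $s_{\alpha_i}$. We prove that $|\Psi(y)|$ is comparable to $\max_i|u_i|^{\nu_{\alpha_i}}$, and this determines the degree of $\Psi$.

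\begin{remark}
For Coxeter elements, sums over reflection factorizations with weights of this kind were studied by Chapuy and Douvropoulos \cite{CD}. Our method does not compute individual Betti numbers, and for $\Gr_\gamma$ we treat only the equivalued case.
\end{remark}

The paper is organized as follows. Section \ref{sec:tools} collects the facts we need about affine Springer fibers, local systems and Hitchin fibers. In Section \ref{sec:main} we construct the space of covers and the map $\Psi$, and in Section \ref{sec:degree} we compute its degree. In Section \ref{sec:hitchin} we relate this degree to the Hitchin fibration and prove the three theorems. Section \ref{sec:daha} discusses the Sommers region and DAHA representations, and Section \ref{sec:examples} contains examples.

\section{Tools and definitions}\label{sec:tools}

We fix a maximal torus $T$ with Lie algebra $\ft$, a $W$-invariant Hermitian norm on $\ft$, and the quotient map $p=(p_1,\ldots,p_r):\ft\to\ft/W=\C^r$ given by basic invariants of degrees $d_i$. Cohomology is taken with complex coefficients.

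\subsection{Affine Springer fibers}

Let $F=\C((t))$, $\cO=\C[[t]]$, and let $I\subset G(\cO)$ be an Iwahori subgroup. Then
$$
\Fl_\gamma=\{g\in G(F)/I:\Ad(g^{-1})\gamma\in\Lie I\},\qquad
\Gr_\gamma=\{g\in G(F)/G(\cO):\Ad(g^{-1})\gamma\in\fg(\cO)\}.
$$
The conjugacy class of $\gamma$ is determined by the series
$$
\gamma(t)=\sum_{\mu\ge0}X_\mu t^\mu,\qquad wX_\mu=e^{2\pi i\mu}X_\mu .
$$
Note that $\nu_{w\alpha}=\nu_\alpha$, and that $\nu_\alpha>0$ if $\alpha$ vanishes on $\ft^w$. The centralizer $J$ of $\gamma$ is a torus over $F$. The loop group $J(F)$ acts on $\Fl_\gamma$ and $\Gr_\gamma$, and its group of components is $\Lambda_w$. For elliptic $\gamma$ both fibers are projective varieties \cite{KL}.

\begin{lemma}\label{lem:jet}
Let $D=\sum_\alpha\nu_\alpha$. If $\gamma'\in\Lie J(F)$ and $\gamma'(t)-\gamma(t)$ has order at least $D+1$, then $\Fl_{\gamma'}=\Fl_\gamma$ and $\Gr_{\gamma'}=\Gr_\gamma$.
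\end{lemma}

\begin{proof}
Let $\mathfrak j\subset\Lie J(F)$ be the lattice of elements of nonnegative order. The gradients of the basic invariants at $\gamma$ span a sublattice of $\mathfrak j$ of colength at most $D$, since their determinant is proportional to $\prod_{\alpha>0}\alpha(\gamma(t))$. They lie in $\Ad(g)\fg(\cO)$ whenever $\gamma$ does. In that case $t^{D+1}\mathfrak j\subset\Ad(g)\,t\fg(\cO)\subset\Ad(g)\Lie I$. This gives one inclusion, and the other follows by symmetry.
\end{proof}

\subsection{Reflection factorizations}

We use two facts from \cite{Ca}. First, an element $x$ of a finite real reflection group is a product of $\ell(x)$ reflections of this group. Second, a product of reflections in linearly independent roots fixes exactly the intersection of their mirrors. In particular, the roots of a sequence in $\Red(w)$ are linearly independent and vanish on $\ft^w$.

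\begin{lemma}\label{lem:empty}
If $\gamma$ is elliptic and $\Red_\kappa(w)$ is empty, then the $\kappa$-parts of $H^*(\Fl_\gamma)$ and $H^*(\Gr_\gamma)$ vanish.
\end{lemma}

\begin{proof}
The center of $G$ acts trivially on both varieties. Its image in $\Lambda_w$ is the image of $(1-w)P^\vee$, where $P^\vee$ is the coweight lattice. So if one of the $\kappa$-parts is nonzero, then an extension $\widetilde\kappa:P^\vee\to\C^*$ of $\kappa$ is fixed by $w$. By Steinberg's theorem \cite{St}, the stabilizer of $\widetilde\kappa$ in $W$ is generated by reflections. These are the $s_\alpha$ with $\kappa(\alpha^\vee)=1$. Therefore $w$ is a product of $r$ such reflections.
\end{proof}

\subsection{Local systems}

By a {\em local system} we mean a $W$-torsor on the complement of a finite subset of $\PP^1$, together with the associated flat bundle $\VV$ with fiber $\ft$. Let $w_x$ denote the monodromy at $x$. A holomorphic section of $\VV$ is a multivalued function with values in $\ft$. In a local coordinate $z$ at $x$ it has an expansion $\sum X_\mu z^\mu$ with $w_xX_\mu=e^{2\pi i\mu}X_\mu$. We call it {\em regular} at $x$ if only $\mu\ge0$ occur.

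The regular sections form a vector bundle $\cV$ on $\PP^1$. The Killing form identifies $\cV^\vee$ with the sheaf of sections with exponents $\mu>-1$. By the maximum principle, $H^0(\cV)$ is the space of monodromy invariants. The eigenvalues of $w_x$ come in conjugate pairs, so $\deg\cV=-\frac12\sum_x\ell(w_x)$ and
\begin{equation}\label{eq:rr}
h^1(\cV)=h^0(\cV)-r+\frac12\sum_x\ell(w_x).
\end{equation}
By Serre duality, $H^1(\cV)$ is dual to the space of {\em regular forms}, that is, of $\VV$-valued holomorphic $1$-forms $\sum X_\mu z^\mu dz$ with $\mu>-1$ at every point.

The constant in the following estimate does not depend on the positions of the branch points.

\begin{lemma}\label{lem:uniform}
There is a constant $C$, depending only on $W$, with the following property. Let $\VV$ be a local system without nonzero invariants. Let $\sigma$ be a bounded smooth section of $\VV$ such that $\partial\sigma/\partial\bar t$ is bounded and vanishes near $\infty$. Then
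$$
\sup|\sigma|\le C\,\|\bar\partial\sigma\|,\qquad\text{where}\quad
\|\bar\partial\sigma\|:=\sup_{z\in\C}\int_\C\frac{|\partial\sigma/\partial\bar t|}{|t-z|}\,d\mathrm{Area}(t).
$$
\end{lemma}

\begin{proof}
Normalize so that $\sup|\sigma|=1$. The function $p(\sigma)$ is single-valued and bounded. By Liouville's theorem it differs by a constant from the Cauchy transform of its $\bar\partial$-derivative. Hence its image has diameter at most $C'\|\bar\partial\sigma\|$, with $C'$ depending only on $W$. The closure of this image meets the image of the unit sphere of $\ft$.

For each unit vector $v$ choose a neighborhood $U_v$ of $p(v)$ whose preimage is a disjoint union of neighborhoods of the points of $Wv$, permuted by $W$. Finitely many $U_v$ cover the image of the sphere. If $\|\bar\partial\sigma\|$ is smaller than a certain constant, then $p(\sigma)$ takes values in a single $U_v$. A branch of $\sigma$ which starts near $v$ then stays near $v$, so the monodromy fixes $v$. This is a contradiction.
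\end{proof}

\subsection{Hitchin fibers}\label{sub:hitchin}

Fix a large even number $N$ and put $L=\cO_{\PP^1}(N\infty)$. Let $\cA$ be the space of polynomial maps $b:\C\to\ft/W$ with $\deg b_i\le Nd_i$. We consider two cases in parallel.

In the {\em spherical case}, $\cM$ is the stack of pairs $(E,\varphi)$, where $E$ is a $G$-bundle on $\PP^1$ and $\varphi\in H^0(\ad E\otimes L)$, and $f:\cM\to\cA$ is the Hitchin map. In the {\em flag case} we add a Borel subalgebra of $\ad E|_0$ containing $\varphi(0)$. The image of $\varphi(0)$ in the abstract Cartan subalgebra is a vector $\lambda\in\ft$, and $f$ takes values in the smooth variety $\{(b,\lambda):p(\lambda)=b(0)\}$. In both cases we write $\cM_b$ for the space of isomorphism classes in a fiber of $f$, suppressing $\lambda$.

If the discriminant of $b$ is not identically zero, then $b=p(v_b)$ for a multivalued function $v_b$. This is a section of a local system $\VV_b$, with monodromy group $W_b$ and bundle of regular sections $\cV_b$. The generic centralizer is a torus $J_b$ over $\C(t)$, and $\cV_b$ is the Lie algebra of its N\'eron model. Over the open set where $W_b$ has no nonzero invariants, the following facts are known; see \cite[\S\S4.3, 4.8, 4.10, 4.15, 6.1]{Ngo} and \cite[\S2]{Yun}.

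\begin{enumerate}
\item[(H1)] The stack $\cM$ is Deligne--Mumford and $f$ is proper.
\item[(H2)] A smooth family of commutative group stacks $\mathcal P_b$ acts on the fibers of $f$ with affine stabilizers. The maximal abelian quotient of the identity component of $\mathcal P_b$ has dimension $h^1(\cV_b)$.
\item[(H3)] Suppose that $h^1(\cV_b)=0$. Let $S$ be a finite set containing $0$, $\infty$ and the zeros of the discriminant, and put $\Gamma=J_b(\PP^1\setminus S)$. Then $\cM_b$ is homeomorphic to $\Gamma\backslash\prod_{x\in S}\cM_{b,x}$. Here $\cM_{b,x}$ is the affine Springer fiber of $v_b$ at $x$ in the affine Grassmannian, except that in the flag case $\cM_{b,0}$ is the part of the fiber in the flag variety with the given $\lambda$. Moreover, the sequence
$$
\Gamma\to\bigoplus_{x\in S}\Lambda_{w_x}\to Q^\vee_{W_b}\to0
$$
is exact, where the last group is the group of coinvariants.
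\end{enumerate}

Statement (H3) combines the product formula with the description of the components of the group of torsors under the connected N\'eron model. This group is discrete here, because its Lie algebra is $H^1(\cV_b)$.

\section{Main constructions}\label{sec:main}

Until Section \ref{sub:nonelliptic} we assume that $\gamma$ is elliptic. In view of Lemma \ref{lem:empty}, we also assume that $\Red_\kappa(w)$ is nonempty. In the spherical case we assume that all $\nu_\alpha$ are equal to $\nu$.

\subsection{A global model}

Choose $(\beta_1,\ldots,\beta_r)\in\Red_\kappa(w)$ and distinct points $z_1,\ldots,z_r\in\C^*$. There is a local system $\VV_0$ with monodromy $w$ at $0$, monodromy $s_{\beta_j}$ at $z_j$, and no other branch points. Its monodromy group fixes $\kappa$ and has no invariants in $\ft$. By \eqref{eq:rr} we have $H^0(\cV_0)=H^1(\cV_0)=0$, so $\cV_0\cong\cO(-1)^r$. Hence for $N$ large we can find $v_0\in H^0(\cV_0\otimes L)$ such that:
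\begin{enumerate}
\item at $0$, the difference $v_0-\gamma(t)$ has order at least $D+1$;
\item at $z_j$, the function $\beta_j(v_0)$ has order $1/2$, and the other positive roots do not vanish on $v_0$;
\item at $\infty$, the coefficient of $t^N$ in $v_0$ lies on no mirror.
\end{enumerate}
Put $a=p(v_0)\in\cA$. By Lemma \ref{lem:jet} we may assume that $\gamma(t)=v_0$. After rescaling $t$, we may also assume that the discriminant of $a$ has no zeros in $0<|t|\le1$.

\subsection{The space of covers}

\begin{definition}
A {\em cover} $y$ consists of a set of $r$ distinct points $u_1,\ldots,u_r$ with $0<|u_i|<1$ and an extension $\VV_y$ of $\VV_0|_{|t|\ge1}$ to the unit disc which is branched exactly at the $u_i$, with reflections as monodromies. In the flag case we also fix a trivialization of the $W$-torsor at $t=0$.
\end{definition}

The covers form a complex manifold $Y^\circ$, which is a finite covering space of the space of configurations $\{u_1,\ldots,u_r\}$. Join the points $u_i$ to the unit circle by disjoint paths along which $|t|$ increases. Transport along these paths identifies the monodromy at $u_i$ with a reflection $s_{\alpha_i}$. If the points are numbered in the order of the paths, then $(\alpha_1,\ldots,\alpha_r)\in\Red(w)$. For fixed points and paths, each element of $\Red(w)$ comes from exactly $e$ covers, where $e=|W|$ in the flag case and $e=1$ in the spherical case.

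The lattice spanned by the $\alpha_i^\vee$ does not depend on the paths. Hence the condition $(\alpha_1,\ldots,\alpha_r)\in\Red_\kappa(w)$ defines a union $Y^\circ_\kappa$ of components of $Y^\circ$.

\subsection{The map $\Psi$}

By \eqref{eq:rr} we have $H^0(\cV_y)=H^1(\cV_y)=0$. Therefore there is a unique section $v_y\in H^0(\cV_y\otimes L)$ with the same polar part at $\infty$ as $v_0$. It depends holomorphically on $y$. Near the unit circle it has an expansion $v_y=\sum_{\mu\in\mathbb Q}X_\mu(y)t^\mu$.

\begin{definition}
The map $\Psi:Y^\circ\to\ft$ is given by
$$
\Psi(y)=v_y(0)\quad\text{in the flag case},\qquad
\Psi(y)=\sum_{-1<\mu<0}X_\mu(y)\quad\text{in the spherical case}.
$$
\end{definition}

In the spherical case we take coordinates $\Psi_i$ in an eigenbasis of $w$, numbered so that $\Psi_i$ is a component of $X_{-\theta_i}(y)$.

\begin{lemma}\label{lem:simple}
If $d\Psi$ is invertible at $y$, then $\alpha_i(v_y)$ has order exactly $1/2$ at $u_i$ for all $i$.
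\end{lemma}

\begin{proof}
Near $u_i$ we have $v_y=A(t)+(t-u_i)^{1/2}B(t)\alpha_i^\vee$, where $A$ and $B$ are holomorphic in $(t,y)$ and $\alpha_i(A)=0$. If $B(u_i)=0$, then $\partial v_y/\partial u_i$ is regular everywhere, including $\infty$. Since $H^0(\cV_y)=0$, it vanishes, and so does $\partial\Psi/\partial u_i$.
\end{proof}

\subsection{The size of a cover}

Let $\mu_1<\cdots<\mu_k$ be the distinct values of $\nu_\alpha$, and put $\mu_{k+1}=\infty$. Write
$$
\gamma(t)=\gamma_1+\cdots+\gamma_k,\qquad \gamma_j=\sum_{\mu_j\le\mu<\mu_{j+1}}X_\mu t^\mu .
$$
A root $\alpha$ vanishes identically on $\gamma_1+\cdots+\gamma_j$ if and only if $\nu_\alpha>\mu_j$. If $\nu_\alpha=\mu_j$, then $\alpha(X_{\mu_j})\ne0$.

\begin{definition}
The {\em size} of a cover is $\eps(y):=\max_i|u_i|^{\nu_{\alpha_i}}$.
\end{definition}

\begin{lemma}\label{lem:size}
The size does not depend on the choice of paths. Each $\gamma_j$ extends from the unit circle to a regular section of $\VV_y$ on the annulus $\eps(y)^{1/\mu_j}<|t|\le1$.
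\end{lemma}

\begin{proof}
Cut the annulus $\rho<|t|\le1$ along the paths. We see that $\gamma_1+\cdots+\gamma_j$ extends to it as a regular section if and only if it is fixed by all $s_{\alpha_i}$ with $|u_i|>\rho$. This means that $\nu_{\alpha_i}>\mu_j$ for all such $i$, and then each summand extends too. So the number $\rho_j=\max\{|u_i|:\nu_{\alpha_i}\le\mu_j\}$, taken to be $0$ if the set is empty, does not depend on the paths. It remains to note that $\eps=\max_j\rho_j^{\mu_j}$.
\end{proof}

The same paths can be used for all nearby covers. Thus, locally on $Y^\circ$, the function $\log\eps$ equals $\max_i\nu_{\alpha_i}\log|u_i|$ with constant coefficients $\nu_{\alpha_i}$. In particular, it is plurisubharmonic.

\section{The degree of $\Psi$}\label{sec:degree}

\subsection{A two-sided estimate}

We write $A\asymp B$ if the ratio $A/B$ is bounded away from $0$ and $\infty$.

\begin{proposition}\label{prop:estimate}
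For covers of sufficiently small size the following hold.
\begin{enumerate}
\item On the unit circle, $|v_y-v_0|\le C\eps(y)$.
\item In the flag case, $|\Psi(y)|\asymp\eps(y)$.
\item In the spherical case, $\max_i|\Psi_i(y)|^{1/(\nu+\theta_i)}\asymp\eps(y)^{1/\nu}$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Upper bounds.} Put $R_j=\eps^{1/\mu_j}$. Fix a smooth function $\eta$ on $\mathbb R$ which vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$. By Lemma \ref{lem:size}, the formulas
$$
\widetilde\gamma=\sum_j\eta(|t|/R_j)\,\gamma_j\quad\text{for }|t|\le1,\qquad
\widetilde\gamma=v_0\quad\text{for }|t|\ge1
$$
define a smooth section of $\VV_y$. Its $\bar\partial$-derivative is supported on the annuli $2R_j\le|t|\le3R_j$, and is at most $C\eps/R_j$ on the $j$th one. Hence $\|\bar\partial\widetilde\gamma\|\le C\eps$. The difference $v_y-\widetilde\gamma$ is bounded, since the poles at $\infty$ cancel. Lemma \ref{lem:uniform} gives
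\begin{equation}\label{eq:close}
\sup|v_y-\widetilde\gamma|\le C\eps .
\end{equation}
This proves (1). It also gives the upper bound in (2), because $\widetilde\gamma(0)=0$. In the spherical case $k=1$. Cauchy's estimate on the circle $|t|=3R_1$ gives $|X_{-\theta}(y)|\le C\eps R_1^{\theta}=CR_1^{\nu+\theta}$ for $\theta>0$, which is the upper bound in (3).

{\em Lower bounds.} Suppose that the lower bound fails along a sequence of covers with $\eps\to0$. Passing to a subsequence, we find $j$ such that each cover has a branch point $u$, with root $\alpha$, satisfying $|u|=R_j$ and $\nu_\alpha=\mu_j$. Put $\mu=\mu_j$, $X=X_\mu$ and $z=t/R_j$. Consider the regular section
$$
\tau=\eps^{-1}(v_y-\gamma_1-\cdots-\gamma_{j-1})
$$
on the annulus $3R_{j-1}<|t|<2R_{j+1}$, where $R_0=0$ and $R_{k+1}=1/2$. In the coordinate $z$ these annuli exhaust $\C^*$. By \eqref{eq:close} we have $|\tau|\le C(1+|z|^\mu)$, and $|\tau-\eps^{-1}\gamma_j|\le C$ for $|z|\ge3$. Also $\eps^{-1}\gamma_j\to z^\mu X$.

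After passing to a further subsequence, the points $u_i/R_j$ converge in $\PP^1$, and away from their limits the local systems converge to a local system $\LL$. By Montel's theorem we may assume that the sections $\tau$ converge as well. We denote the limit again by $\tau$. It is regular on $\C$, and $\tau-z^\mu X$ is regular at $\infty$.

Call the set of branch points tending to a given $x\in\C$ a {\em cluster}. The monodromy $w_x$ of $\LL$ is the product of the reflections in the cluster, and $w_\infty^{-1}$ is the product over all clusters. For a system of loops adapted to the clusters, these are subproducts of a factorization of $w$ into $r$ reflections, so their roots are linearly independent. This has three consequences:
\begin{itemize}
\item a vector fixed by $w_x$ is fixed by every reflection in the cluster;
\item a vector fixed by $w_\infty$ is an invariant of $\LL$;
\item $\ell(w_\infty)=\sum_{x\in\C}\ell(w_x)$.
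\end{itemize}
By \eqref{eq:rr}, the last two imply that $\LL$ has no nonzero regular forms. We claim that $z\tau'=\mu\tau$.

In the spherical case our assumption is that $\Psi_i/R_1^{\nu+\theta_i}\to0$ for all $i$. So the expansion of $\tau-z^\mu X$ at infinity has no powers of $z$ with exponents in $(-1,0)$. It has no integer exponents either, because here $w_\infty^{-1}=w$ is elliptic. Therefore $(z\tau'-\mu\tau)\,dz$ is a regular form, and it vanishes.

In the flag case our assumption is that $v_y(0)/\eps\to0$. We first show that $\tau(0)=0$. Take a small disc $|z|\le\delta$ containing only the cluster at $0$. On it, the vectors fixed by $w_0$ form a constant orthogonal summand of $\VV_y$. The projection of $v_y$ to this summand is an ordinary holomorphic function, so its mean value on the circle $|z|=\delta$ is $o(\eps)$. The projections of $\gamma_1,\ldots,\gamma_{j-1}$ are single-valued on this circle and involve only positive powers of $t$, so they have mean value $0$. In the limit we get $\tau(0)=0$.

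It follows that $\omega=(z\tau'-\mu\tau)\,dz/z$ is a regular form on $\C$, with at most a logarithmic pole at $\infty$. Its residue there is fixed by $w_\infty$, so it is an invariant of $\LL$. The residue theorem, applied to the invariant component of $\omega$, shows that this residue is zero. Hence $\omega$ is a regular form, and it vanishes.

In both cases we conclude that $\tau=z^\mu X$. Since $\tau$ is regular at each $x\in\C^*$, the flat continuation of $X$ is fixed by $w_x$, and hence by every reflection in the cluster at $x$. So far enough along the sequence, $t^\mu X$ extends as a regular section of $\VV_y$ over all these clusters. It extends over the branch points with $|u_i|>R_j$ in any case. In particular it extends along the path to $u$ and over $u$, which gives $\alpha(X)=0$. This contradicts $\nu_\alpha=\mu$.
\end{proof}

\subsection{Counting preimages}

Let $Y$ be the normalization of the $r$th symmetric power of the unit disc in the covering $Y^\circ_\kappa$. Let $Y_0\subset Y$ be the finite set of points where all $u_i$ vanish. By Proposition \ref{prop:estimate}, $\Psi$ extends holomorphically to a neighborhood of $Y_0$, where it vanishes exactly on $Y_0$. So it is a finite map there. Let $\deg_\kappa\Psi$ be the number of preimages near $Y_0$ of a generic small vector.

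\begin{proposition}\label{prop:degree}
In the flag case $\deg_\kappa\Psi$ equals the right hand side of Theorem \ref{thm:kappa}. In the spherical case it equals the right hand side of Theorem \ref{thm:gr}.
\end{proposition}

\begin{proof}
We work on a resolution of $Y$ which is an isomorphism over $Y^\circ_\kappa$, in a small neighborhood of the preimage $E$ of $Y_0$. We use the Monge--Amp\`ere measure of a bounded plurisubharmonic function \cite{BT}, normalized by $dd^c\log|z|=\delta_0$. It puts no mass on proper analytic subsets. By Stokes' theorem, its total mass does not change if the function is changed on a compact subset. For a plurisubharmonic function $\psi$ which tends to $-\infty$ along $E$ and is locally bounded elsewhere, put
$$
m(\psi)=\int\big(dd^c\max(\psi,c)\big)^r,\qquad c\ll0 .
$$
For the functions considered below this measure is supported on $\{\psi=c\}$.

If $\Xi$ is a finite holomorphic map to $\C^r$ vanishing exactly on $Y_0$, then $m(\log|\Xi|)=\deg\Xi$.

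The function $\log\eps$ is locally bounded away from $E$, so it extends plurisubharmonically across the complement of $Y^\circ_\kappa$. Locally on $Y^\circ_\kappa$, its measure is $\prod_i\nu_{\alpha_i}$ times the normalized Haar measure on the torus $\{\nu_{\alpha_i}\log|u_i|=c\text{ for all }i\}$. Up to a set of measure zero, the $u_i$ have distinct arguments in $(0,2\pi)$. Using radial paths, we divide this part of $Y^\circ_\kappa$ into cells, $e$ of them for each element of $\Red_\kappa(w)$. In a cell the order of the arguments is prescribed, so it contains a fraction $1/r!$ of the torus. Thus
\begin{equation}\label{eq:mass}
m(\log\eps)=\frac{e}{r!}\sum_{\Red_\kappa(w)}\nu_{\alpha_1}\cdots\nu_{\alpha_r}.
\end{equation}

If $\psi_1-\psi_2$ is bounded, then $m(\psi_1)=m(\psi_2)$. This is Demailly's comparison theorem \cite{De}, and we recall the argument. Fix $\delta>0$, then take $A\gg0$ and $c\ll0$. The function $\max((1+\delta)\psi_1,\psi_2-A,c)$ equals $(1+\delta)\psi_1$ near the boundary of our neighborhood, and it equals $\max(\psi_2-A,c)$ near $\{\psi_2-A\le c\}$. Hence $m(\psi_2)\le(1+\delta)^rm(\psi_1)$. Now let $\delta\to0$ and exchange the two functions.

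In the flag case the claim follows from \eqref{eq:mass} and Proposition \ref{prop:estimate}(2). In the spherical case choose $K>0$ such that all $K/(\nu+\theta_i)$ are integers, and put $\Xi_i=\Psi_i^{K/(\nu+\theta_i)}$. Then $|\Xi|\asymp\eps^{K/\nu}$, so
$$
\deg_\kappa\Psi\cdot\prod_i\frac{K}{\nu+\theta_i}=\deg\Xi=\Big(\frac K\nu\Big)^r\,\frac{\nu^r\,\sharp\Red_\kappa(w)}{r!}.\qedhere
$$
\end{proof}

\section{Relation to the Hitchin fibration}\label{sec:hitchin}

We work in a small neighborhood of $a$ in the base of $f$; in the flag case $a$ stands for $(a,0)$. For $b$ in this neighborhood, $v_b$ is close to $v_0$ away from the zeros of the discriminant of $a$. In particular, $\VV_b$ has monodromy $w$ along the unit circle, so (H1)--(H3) apply.

\subsection{Euler characteristics of the fibers}

Near $\infty$ the branch $v_b$ identifies $J_b$ with $T$. Each $\xi\in Q^\vee$ therefore defines a section $\cO(\infty)^\xi$ of $\mathcal P$. This gives an action of $Q^\vee$ on $\cM$ which preserves the fibers of $f$ and commutes with $\mathcal P$. For a $Q^\vee$-stable subspace $Z$, let $\chi_\kappa(Z)$ be the Euler characteristic of the generalized $\kappa$-eigenspace in $H^*(Z)$. If $Z$ is compact and carries a circle action commuting with $Q^\vee$, then by the Gysin sequence $\chi_\kappa(Z)$ equals $\chi_\kappa$ of the fixed locus.

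\begin{lemma}\label{lem:fibers}
\leavevmode
\begin{enumerate}
\item If $h^1(\cV_b)>0$, then $\chi_\kappa(\cM_b)=0$.
\item The number $\chi_\kappa(\cM_a)$ equals $\chi_\kappa(\Fl_\gamma)$ in the flag case and $\chi_\kappa(\Gr_\gamma)$ in the spherical case.
\item Suppose that $h^1(\cV_b)=0$, that $0$ is not a branch point, and that at every branch point the monodromy is a reflection $s_\alpha$ and $\alpha(v_b)$ has order $1/2$. In the flag case suppose also that $\lambda$ lies on no mirror. Then $\chi_\kappa(\cM_b)$ equals $1$ if $\kappa(\alpha^\vee)=1$ for all these roots, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a circle in the identity component of $\mathcal P_b$ with nontrivial image in the abelian quotient. It has no fixed points, since the stabilizers are affine.

(2) and (3). We use (H3), with $b=a$ in case (2). For each $x\in S$ the torus $(T^{w_x})^\circ$ acts on $\cM_{b,x}$, and its fixed locus is the affine Springer fiber for the Levi subgroup centralizing this torus. If $x$ is not a branch point, this fixed locus is the lattice $\Lambda'_x=Q^\vee$. If $w_x=s_\alpha$ and $\alpha(v_b)$ has order $1/2$, it is $\Lambda'_x=Q^\vee/\Z\alpha^\vee$. Indeed, this group indexes the components of the affine Grassmannian of the Levi subgroup, and the affine Springer fiber for $SL_2$ with $\nu_\alpha=1/2$ is a point.

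So we may replace $\cM_b$ by $Z=\Gamma\backslash(Z_0\times\Lambda')$, where $\Lambda'$ is the product of the groups $\Lambda'_x$. In case (2), $Z_0$ is $\Fl_\gamma$ or $\Gr_\gamma$ and $x=0$ is omitted from $\Lambda'$. In case (3), $Z_0$ is a point. The group $\Gamma$ acts on $\Lambda'$ by translations, with finitely many orbits and finite stabilizers. Hence $H^*(Z)$ is the space of $\Gamma$-equivariant functions $\Lambda'\to H^*(Z_0)$.

This space is spanned by the products of a character of $\Lambda'$ with a $\Lambda_w$-eigenvector in $H^*(Z_0)$ for which the combined character is trivial on $\Gamma$. By the exact sequence in (H3), such combined characters are exactly the $W_b$-invariant characters of $Q^\vee$ which are trivial on the coroots $\alpha^\vee$ above. The lattice $Q^\vee$ acts through $\Lambda'_\infty$. Therefore the $\kappa$-part of $H^*(Z)$ is zero unless $\kappa$ is such a character, and otherwise it is the $\kappa^{\pm1}$-part of $H^*(Z_0)$. The sign is immaterial, because the action on $H^*(Z_0)$ is defined over $\mathbb Q$. In case (2) the condition holds by the choice of the $\beta_j$.
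\end{proof}

\subsection{A transversal slice}

The discriminant of $a$ has a simple zero at $z_j$, so the discriminant of $b$ has a unique zero $z_j(b)$ nearby. Let $\Pi(b)\in\C^r\times\ft^N$ consist of the numbers $z_j(b)$ and the polar part of $v_b$ at $\infty$. We also define $\Psi$ on the base. In the flag case it is $\lambda$. In the spherical case it is the sum of the coefficients of $t^\mu$, $-1<\mu<0$, in the expansion of $v_b$ near the unit circle. Note that $\Psi(a)=0$.

\begin{lemma}\label{lem:transversal}
At every point over $a$, the stack $\cM$ is smooth and the map $(\Psi,\Pi)\circ f$ is a submersion.
\end{lemma}

\begin{proof}
In the spherical case put $\fp=\fp'=\ad E$ and $L'=L$. In the flag case let $\fp$ and $\fp'$ be the subsheaves of $\ad E$ of sections whose value at $0$ lies in the Borel subalgebra and in its nilradical, respectively, and put $L'=L(-0)$. In both cases the Killing form identifies $\fp'\otimes L$ with $\fp^\vee\otimes L'$. Deformations, with $\lambda$ fixed in the flag case, are governed by the complex
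$$
\mathcal C=[\,\fp\xrightarrow{\ \ad\varphi\ }\fp'\otimes L\,].
$$
Let $\mathcal K$ be its kernel and $\mathcal Q$ its cokernel. Then $\mathcal Q/\mathrm{torsion}=\mathcal K^\vee\otimes L'$. Sections of $\mathcal K$ lie in the generic centralizer and have integral eigenvalues, so $\mathcal K$ is a subsheaf of $\cV_0$ of full rank. Thus $\cV_0^\vee\otimes L'\subset\mathcal Q/\mathrm{torsion}$, with torsion quotient.

Since $\cV_0^\vee\cong\cO(1)^r$, we get $\mathbb H^2(\mathcal C)=H^1(\mathcal Q)=0$. So $\cM$ is smooth, and in the flag case $\lambda$ is a submersion. On a curve the maps $\mathbb H^1(\mathcal C)\to H^0(\mathcal Q)\to H^0(\mathcal Q/\mathrm{torsion})$ are surjective. Therefore every $\sigma\in H^0(\cV_0^\vee\otimes L')$ is the derivative of $v_b$ along some tangent vector to $\cM$, which fixes $\lambda$ in the flag case.

The space $H^0(\cV_0^\vee\otimes L')$ contains $H^0(\cV_0\otimes L)$, because regular sections vanish at $0$. The polar part at $\infty$ maps this subspace isomorphically onto $\ft^N$, and the derivatives of $z_j(b)$ and $\Psi$ vanish on it. Since $H^1(\cV_0\otimes L)=0$, the quotient is the full space of allowed singular terms. At $z_j$ the singular term is a multiple of $(t-z_j)^{-1/2}\beta_j^\vee$. Its coefficient is a nonzero multiple of the derivative of $z_j(b)$, since $\beta_j(v_0)$ has order $1/2$. In the spherical case there are also the terms at $0$ with exponents in $(-1,0)$, and they give the derivative of $\Psi$. This proves surjectivity.
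\end{proof}

Let $\cS=\{b:\Pi(b)=\Pi(a)\}$. Choose a line through $0$ in $\ft$ and restrict $\Psi$ to its preimage in $\cS$. By Lemma \ref{lem:transversal}, the function $\Psi\circ f$ has no vanishing cycles. Since $f$ is proper, $Rf_*\C$ has no vanishing cycles with respect to $\Psi$. Concretely, let $B$ be a small closed ball around $a$ and let $c$ be a nonzero point of the line, much smaller than $B$. Put $\cS_c=\cS\cap B\cap\Psi^{-1}(c)$. Then $H^*(\cM_a)\cong H^*(f^{-1}\cS_c)$. This isomorphism comes from restriction maps, so it commutes with $Q^\vee$. The Leray spectral sequence expresses the result as an integral with respect to the Euler characteristic:
\begin{equation}\label{eq:integral}
\chi_\kappa(\cM_a)=\int_{\cS_c}\chi_\kappa(\cM_b)\,d\chi(b).
\end{equation}

\subsection{Proof of Theorems \ref{thm:kappa} and \ref{thm:gr}}

By Lemma \ref{lem:fibers}(1), only the points with $h^1(\cV_b)=0$ contribute to \eqref{eq:integral}. Let us describe them.

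For $b\in\cS\cap B$, the branch points of $\VV_b$ lie in small discs around the zeros of the discriminant of $a$. The disc around $z_j$ contains only $z_j$, with a reflection as monodromy. The monodromies in the disc around $0$ have product $w$, so the sum of their $\ell(w_x)$ is at least $r$. By \eqref{eq:rr}, we have $h^1(\cV_b)=0$ if and only if this sum is exactly $r$ and there are no branch points in the remaining discs. In that case $\VV_b$ is an extension of $\VV_0|_{|t|\ge1}$, and $v_b$ is its unique section with the polar part of $v_0$. So $b$ is determined by $\VV_b$.

The extensions with fewer than $r$ branch points in $0<|t|<1$ form finitely many families of dimension less than $r$, and the values of $\Psi$ on them have measure zero. By Sard's theorem, almost every small $c\in\ft$ therefore has the following properties: it avoids these values, the mirrors and $\Psi(Y\setminus Y^\circ_\kappa)$, and it is a regular value of $\Psi$ on $Y^\circ$. By Fubini's theorem we can choose the line and the point $c$ in \eqref{eq:integral} so that $c$ has these properties.

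Then every $b\in\cS_c$ with $h^1(\cV_b)=0$ equals $p(v_y)$ for a unique cover $y$ of small size with $\Psi(y)=c$. In the flag case the trivialization at $0$ is determined by $v_y(0)=c$. Conversely, let $y$ be a cover of small size with $\Psi(y)=c$. By Proposition \ref{prop:estimate}, $\eps(y)$ tends to $0$ with $c$, and $v_y$ tends to $v_0$ on the unit circle. Hence $p(v_y)\in\cS_c$ once $c$ is small enough.

By Lemma \ref{lem:simple}, these finitely many points satisfy the assumptions of Lemma \ref{lem:fibers}(3). Such a point contributes $1$ to \eqref{eq:integral} if $y\in Y^\circ_\kappa$, and $0$ otherwise. Thus $\chi_\kappa(\cM_a)=\deg_\kappa\Psi$. Both theorems now follow from Lemma \ref{lem:fibers}(2) and Proposition \ref{prop:degree}. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:nonelliptic}

For elliptic $\gamma$, sum Theorem \ref{thm:kappa} over $\kappa$. A character of $Q^\vee$ which is trivial on $\alpha_1^\vee,\ldots,\alpha_r^\vee$ is automatically $w$-invariant, and the number of such characters is $[Q^\vee:\sum\Z\alpha_i^\vee]$. This gives the formula.

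In general, let $A$ be the maximal split subtorus of $J$. After conjugation, $A\subset T$ has cocharacter lattice $L_\gamma$, and $\gamma$ lies in the Lie algebra of the Levi subgroup $M=Z_G(A)$. The derived group $M'$ is simply connected of rank $\ell$. The projection $\gamma'$ of $\gamma$ to its Lie algebra is elliptic, with the same $w$ and the same valuations for the roots of $M$.

The Euler characteristic of $\Fl_\gamma/L_\gamma$ equals that of its $A$-fixed locus. The fixed locus in $\Fl_\gamma$ consists of $[W:W_M]$ copies of the affine Springer fiber of $\gamma$ for $M$. The components of the affine flag variety of $M$ are indexed by $Q^\vee/Q^\vee_M$, and $J(F)$ permutes them transitively. So each of them contains a copy of the fiber $\Fl_{\gamma'}$ for $M'$, and
$$
\chi(\Fl_\gamma/L_\gamma)=[W:W_M]\,[Q^\vee:L_\gamma+Q_M^\vee]\,\chi(\Fl_{\gamma'}).
$$
All the roots occurring in $\Red(w)$ vanish on $\ft^w$, so they are roots of $M$. It remains to apply the elliptic case to $\gamma'$. \qed

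\section{Relation to the Sommers region and DAHA representations}\label{sec:daha}

\subsection{Coxeter slopes}

Let $G$ be simple, let $w$ be a Coxeter element and let $\nu=m/h$ with $m$ coprime to $h$. For $m=1$ the variety $\Fl_\gamma$ is a point. Theorem \ref{thm:kappa} with $\kappa=1$ then gives the classical formula $\sharp\Red(w)=r!\,h^r/|W|$, and Theorem \ref{thm:main} shows that all the indices are equal to $1$. The numbers $h\theta_i$ are the exponents $e_i$ of $W$. So for every $m$ we recover
$$
\chi(\Fl_\gamma)=m^r,\qquad \chi(\Gr_\gamma)=\frac1{|W|}\prod_{i=1}^r(m+e_i).
$$
These are the numbers of alcoves and of lattice points in the Sommers region. For $SL_n$ they count the $m/n$-parking functions and the increasing ones among them \cite{GMV}.

For any elliptic $\gamma$, Theorem \ref{thm:main} can still be read as a volume. Let an alcove have volume $1$. Then $|W|\,[Q^\vee:\sum\Z\alpha_i^\vee]\prod\nu_{\alpha_i}$ is the volume of the parallelepiped spanned by the vectors $\nu_{\alpha_i}\alpha_i^\vee$. These parallelepipeds tile the zonotope $\sum_{\alpha>0}[0,\nu_\alpha\alpha^\vee]$. Divide each tile equally among the $r!$ orderings of its edges. Then $\chi(\Fl_\gamma)$ is the volume of the part for which the product of the reflections is $w$.

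\subsection{Finite-dimensional representations}

Let $\gamma$ be elliptic and homogeneous of slope $m/d$, so that $w$ is a regular element of order $d$. Oblomkov and Yun \cite{OY} constructed a finite-dimensional module over the rational Cherednik algebra at $m/d$ from the $\Lambda_w$-invariant part of the equivariant cohomology of $\Fl_\gamma$. Theorem \ref{thm:kappa} computes its dimension, counted with the signs of the cohomological degrees:
$$
\chi_1(\Fl_\gamma)=m^r\cdot\frac{|W|\cdot\sharp\Red(w)}{r!\,d^r}.
$$

\begin{remark}
By Theorem \ref{thm:kappa}, $\chi_1(\Fl_\gamma)$ does not change if the root system is replaced by its dual. Up to the index of Weyl groups, $\chi_\kappa(\Fl_\gamma)$ is given by the formula for $\chi_1$ applied to the subsystem $\{\alpha:\kappa(\alpha^\vee)=1\}$. These are numerical counterparts of the nonstandard and the standard fundamental lemma \cite{Ngo}. Our proof does not use the support theorem.
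\end{remark}

\section{Some examples}\label{sec:examples}

\begin{example}
Let $G=SL_n$ and let $\gamma$ be elliptic, so that its characteristic polynomial defines a plane branch. Let $\nu_{ij}$ be the order of contact of the $i$th and $j$th Puiseux roots. Then
$$
\chi(\Fl_\gamma)=n\sum\nu_{i_1j_1}\cdots\nu_{i_{n-1}j_{n-1}},
$$
where the sum runs over the $n^{n-2}$ factorizations $(i_1j_1)\cdots(i_{n-1}j_{n-1})$ of the long cycle.

For instance, take $n=4$ and the roots $t^{3/2}+t^{7/4}$. The sides of the square $1234$ have weight $3/2$ and its diagonals have weight $7/4$. Four factorizations use no diagonal and twelve use one, so
$$
\chi(\Fl_\gamma)=4\Big(4\cdot\frac{27}8+12\cdot\frac94\cdot\frac74\Big)=243 .
$$
This is also the number of parking functions in the $4\times6$ rectangle, in line with the non-coprime Catalan numbers found for such curves in \cite{GMO}.
\end{example}

\begin{example}
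Let $G=Sp_4$ and $\gamma(t)=(t^{k/2},t^{l/2})$ with odd $k<l$, so that $w=-1$. Two factorizations use the long roots and have index $1$. Two use the short roots and have index $2$. Hence $\chi(\Fl_\gamma)=2kl+4k^2$ and $\chi_1(\Fl_\gamma)=2kl+2k^2$.
\end{example}

\begin{example}
Figure \ref{table} lists some homogeneous fibers with $d\ne h$. The fiber of slope $1/2$ for $Sp_6$ is the one in which Bernstein and Kazhdan found an elliptic curve.
\end{example}

\begin{figure}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$G$ & $\nu$ & factorizations & $\chi(\Fl_\gamma)$ & $\chi_1(\Fl_\gamma)$ & $\chi(\Gr_\gamma)$\\ \hline
$Sp_4$ & $m/2$ & $2$ of index $1$, $2$ of index $2$ & $6m^2$ & $4m^2$ & $3(m+1)^2/4$\\ \hline
$G_2$ & $m/3$ & $3$ of index $1$, $3$ of index $3$ & $8m^2$ & $4m^2$ & $2(m+1)(m+2)/3$\\ \hline
$G_2$ & $m/2$ & $6$ of index $2$ & $18m^2$ & $9m^2$ & $3(m+1)^2/2$\\ \hline
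$Sp_6$ & $m/2$ & $6$ of index $1$, $18$ of index $2$ & $42m^3$ & $24m^3$ & $7(m+1)^3/8$\\ \hline
\end{tabular}
\caption{Euler characteristics of homogeneous affine Springer fibers of slope $\nu=m/d$, with $m$ coprime to $d$.}
\label{table}
\end{figure}

\end{document}
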